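# Stable singularities and breakdown of the symplectic mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed embedded symplectic surface in a compact Kähler–Einstein surface can be moved, by a Hamiltonian isotopy supported in an arbitrarily small ball, to a surface whose mean curvature flow becomes singular in arbitrarily short time. The same holds for all nearby initial surfaces, and no weak continuation of these flows stays symplectic. We also construct singular flows of embedded spheres in $\mathbb{CP}^2$ with arbitrarily small Kähler angle. These results disprove the conjecture that the flow exists for all time when the scalar curvature is positive, together with its generic and weak versions.

## 1. Introduction

Let $(M,\omega,g)$ be a compact Kähler–Einstein surface. The Kähler angle of an oriented immersed surface $\Sigma$ is defined by $\omega|_\Sigma=\cos\alpha\,d\mu$, and $\Sigma$ is *symplectic* if $\cos\alpha>0$. By work of Chen–Tian [CT], Chen–Li [CL1] and Wang [Wa], mean curvature flow keeps $\cos\alpha$ bounded below by a positive constant on finite time intervals, and has no Type I singularities. Chen and Li [CL2] describe the tangent cones at a first singularity as finite unions of complex planes.

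The aim of this theory is to deform symplectic surfaces, through symplectic surfaces, to minimal or holomorphic ones, and so to approach Tian's isotopy conjecture [T]. Its central expectation was stated by Han and Li [HL3].

**Conjecture.** *In a Kähler–Einstein surface of positive scalar curvature, the symplectic mean curvature flow exists for all time and converges to a holomorphic curve.*

**Previous results.** Long-time existence is known for certain graphs [Wa, CLT], for surfaces close to a holomorphic curve in positive scalar curvature [HL1], and in $\mathbb{CP}^2$ under joint pinching of the angle and the second fundamental form [HL3].

In the other direction, Han and Li [HL2, §5] gave a noncompact singular example in $\mathbb C^2$, based on a curve flow studied by Neves [N1]. Almost calibrated Lagrangians in hyperkähler surfaces are symplectic for a rotated Kähler form. So further examples come from the neck pinches of Lotay–Oliveira [LO] in noncompact spaces, and of Székelyhidi [Sz] in a particular compact Calabi–Yau surface. These ambient spaces are Ricci-flat, and the stability proved in [Sz] is among Lagrangian surfaces. For the Lagrangian flow in Calabi–Yau surfaces, Neves [N2] found singularities in every Hamiltonian isotopy class. Cooper–Wolfson [CW] showed that a Brakke flow starting from a singular Lagrangian need not stay Lagrangian.

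**New results.** Let $\Sigma_t$, $0\le t<T$, be a maximal smooth flow of closed oriented surfaces. A *weak continuation* on $[0,\tau)$ consists of an integral Brakke flow $\mu_t$ and a weakly continuous family of integral 2-cycles $C_t$, with $\|C_t\|\le\mu_t$ for almost every $t$, both agreeing with $\Sigma_t$ for $t<T$. This is the type of solution produced by elliptic regularization [I]. Call it *nonnegative* if $C_t(\chi\omega)\ge0$ for all $t$ and all smooth functions $\chi\ge0$. This is the weak form of $\cos\alpha\ge0$.

**Theorem A.** *Let $\Sigma\subset M$ be a closed embedded symplectic surface, $U$ an open set meeting $\Sigma$, and $\tau>0$. There are a Hamiltonian diffeomorphism $\Phi$, generated by a Hamiltonian supported in $U$, and a $C^\infty$ neighborhood $\mathcal U$ of $\Phi(\Sigma)$, consisting of embedded symplectic surfaces, such that for every initial surface in $\mathcal U$:*

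1. *The mean curvature flow becomes singular at a time $T<\tau$.*
2. *No weak continuation on $[0,\tau)$ is nonnegative.*
3. *No tangent flow at a singular point at time $T$ is a union of pairwise transverse planes of multiplicity one.*

The theorem applies, for example, to a line in $\mathbb{CP}^2$. By (3) the singularities are not neck pinches. Distinct complex lines in $\mathbb C^2$ are transverse, so here a tangent cone of the form described in [CL2] must contain a multiple plane.

The surfaces in Theorem A have nearly Lagrangian parts. The next result shows that an angle condition alone cannot rescue the conjecture.

**Theorem B.** *For every $\varepsilon>0$ there is an embedded symplectic sphere of degree two in $\mathbb{CP}^2$, with $\cos\alpha>1-\varepsilon$, whose flow becomes singular before time $\varepsilon$. The flow is embedded until the singular time.*

We make no claim about the isotopy conjecture itself. The flows in Theorem A may acquire double points before time $T$, and we do not identify their tangent flows beyond (3).

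**Idea of Theorem A.** Take a plane curve asymptotic to the $x$-axis, with one counterclockwise curl. Under curve shortening, $\int y\,dx$ grows at rate $2\pi$ until the curl collapses, and is constant afterwards. For a surface swept out by such curves, the symplectic area between two cross-sections is the difference of these integrals. If the curls collapse in a certain order, this area becomes negative.

In our construction, embeddedness requires that the curl which collapses first enclose at least as much area as the other. This is possible because lifetime is not determined by area.

A collapsing loop also appears in [N2], where it is used differently. The ramps of Section 5 go back to Altschuler–Grayson [AG], and our barrier formalism follows Ambrosio–Soner [AS]. Theorem B adapts the area argument of [N1, HL2] to $\mathbb{CP}^2$.

## 2. Tools

On $\mathbb R^4$ we use coordinates $X=(u,v,x,y)$ and the form $\omega_0=du\wedge dv+dx\wedge dy$.

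### 2.1 Smooth flows

Consider a complete immersed surface whose second fundamental form $A$ is bounded with all derivatives. Its *flow* is the maximal solution with curvature bounded on compact time intervals, which is unique by [CY]. Its *lifetime* is the maximal existence time. The flow of a product $\mathbb R\times\Gamma$ is given by curve shortening of $\Gamma$.

We use three standard facts.

* *Pseudolocality* [CY]. If the initial surface is a single graph of small slope through $p$ in a small ball $B_r(p)$, with $|A|\le1/r$, then $|A|\le C/r$ in $B_{cr}(p)$ for $t<\min(cr^2,T)$.
* *Local regularity* [Wh]. Suppose smooth flows, proper in an open set, converge as Brakke flows for $t<0$ to a static plane of multiplicity one. Then they converge smoothly on compact sets, up to time $0$.
* *Graphs* [EH, ES]. Bounded solutions of $f_t=(\arctan f_x)_x$ satisfy interior estimates of all orders. Initial data on $\mathbb R$ that are bounded with all derivatives have global solutions with bounded derivatives.

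**Lemma 1.** *Let $\Sigma_n$ be complete immersed surfaces in $\mathbb R^4$, or in $(M,\rho_n^{-2}g)$ with $\rho_n\to0$, satisfying $|\nabla^kA|\le C_k$. Suppose the flow of every pointed subsequential limit exists on $[0,T']$ with $|A|\le B$. Then for large $n$ the flow of $\Sigma_n$ exists on $[0,T']$ with $|A|\le B+1$. Pointed convergence of the initial surfaces implies smooth pointed convergence of the flows.*

*Proof.* Initially $\sup|A|\le B+o(1)$. Suppose that along a subsequence $\sup|A|$ first reaches $B+1$ at a time $t_n\le T'$. All derivatives of $A$ are uniformly bounded on $[0,t_n]$. Take a limit based at points where $|A|\ge B+\frac12$ at time $t_n$. By uniqueness this is the flow of a pointed limit of the $\Sigma_n$, a contradiction. The last assertion also follows from compactness and uniqueness. ∎

The speeds here are bounded. So if the initial surfaces converge as proper immersions on compact subsets of $\mathbb R^4$, the flows do too.

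Apply Lemma 1 to a smooth compact family of immersed curves in $\mathbb R^3$, all straight outside a fixed parameter interval. It shows that the lifetime is lower semicontinuous on the family. If all lifetimes exceed $T'$, the curvature is uniformly bounded on $[0,T']$.

### 2.2 Generalized flows

Fix $T_+>0$. A *generalized flow with bound $\Lambda$* consists of a closed set $K\subset\mathbb R^4\times[0,T_+)$, with time slices $K_t$, and 2-cycles $C_t$ for rational $t$. Each $C_t$ is supported in $K_t$ and has mass at most $\Lambda$ in every unit ball. We require two properties.

**(V)** If a $C^2$ function $\phi$ has a local maximum on $K$ at $(p,t_0)$, with $t_0>0$, then there is a 2-plane $\Pi\perp D\phi$ such that $\phi_t-\operatorname{tr}_\Pi D^2\phi\ge0$ at that point.

**(H)** If $\beta$ is a compactly supported 2-form, closed near $\bigcup_{t_1\le t\le t_2}K_t$, then $C_{t_1}(\beta)=C_{t_2}(\beta)$.

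Nonnegativity is defined using $\omega_0$. Proper smooth flows satisfy (V) and (H).

Property (V) also holds at local maxima relative to $K\cap\{t\le t_0\}$. To see this, make the maximum strict, subtract $N(t-t_0)_+^3$, and let $N\to\infty$.

Any sequence of generalized flows with bound $\Lambda$ has a subsequence whose sets converge in the Kuratowski sense and whose currents converge weakly. The limit is a generalized flow. Indeed, (V) passes to the limit at strict maxima, and (H) does because $\operatorname{spt}d\beta$ is compact. Nonnegativity is preserved.

**Lemma 2.** *Take a Darboux chart in $M$ with $g$ Euclidean at the origin, and dilate it by $\rho_n^{-1}\to\infty$. Consider weak continuations in $(M,\rho_n^{-2}g)$ on $[0,T_+)$. Suppose their initial surfaces converge smoothly on compact sets to a surface with area at most $\Lambda_0$ in each unit ball. Then a subsequence converges to a generalized flow with a bound $\Lambda(\Lambda_0,T_+)$. It is nonnegative if the continuations are.*

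*Proof.* For a weak continuation let $K$ be the closure of $\bigcup_t\operatorname{spt}\mu_t\times\{t\}$. For $f\ge0$, Brakke's inequality gives
$$\frac d{dt}\int f\,d\mu_t\le\int(f_t-\operatorname{tr}_{T\mu_t}\nabla^2f)\,d\mu_t.\tag{1}$$
The choice $f=(2+5T_+-|X-p|^2-5t)_+^3$ gives the mass bound in $B_1(p)$ for large $n$. By weak continuity, the support and mass conditions on $C_t$ hold at every time.

Suppose the Riemannian version of (V) fails. We may assume that the maximum is strict and has value $0$. By compactness of the Grassmannian, near the point we have $\phi_t-\operatorname{tr}_\Pi\nabla^2\phi\le C|\nabla^\Pi\phi|^2$ for all planes $\Pi$. For small $e>0$, the function $f=(\phi+e)_+^3$ vanishes on $K$ near the boundary of a small neighborhood. On $K$ inside that neighborhood,
$$f_t-\operatorname{tr}_\Pi\nabla^2f\le3(\phi+e)_+(Ce-2)|\nabla^\Pi\phi|^2\le0.$$
By (1), $\int f\,d\mu_t$ vanishes at all nearby times. This contradicts $(p,t_0)\in K$.

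For (H), the continuous function $C_t(\beta)$ takes values in the countable group of periods of $\beta$ on an open set where it is closed. So it is constant.

Both properties pass to the limit as above. ∎

Property (V) gives a maximum principle. Suppose $f\le C(1+|X|)$, and $f_t\le\operatorname{tr}_\Pi D^2f$ for all $\Pi$. If $f\le0$ on $K_{t_1}$, then $f\le 0$ on $K$ at all later times. To see this, apply (V) at a first zero of $f-e(1+|X|^2+5t)$. Taking $f=R^2-|X-p|^2-4(t-t_1)$ gives
$$\operatorname{dist}(p,K_{t_1})\le2\sqrt{t-t_1}\qquad(p\in K_t,\ t\ge t_1).\tag{2}$$

Now suppose that $v$ and $y$ are bounded on $K_0$ and vanish there for large $|x|$. The functions $\pm v-Ce^{t\pm x}$ and $\pm y-Ce^{t\pm x}$ give
$$|v|+|y|\le Ce^{-|x|}\quad\text{on }K.\tag{3}$$
For compactly supported $\psi(u)$ we can therefore define
$$I_t(\psi)=C_t\big(\psi(u)\,y\,du\wedge dx\big).$$
Let $\zeta$ be an even cutoff equal to $1$ on $[-1,1]$, and set $\zeta_S=\zeta(x/S)$. The cycle $C_t$ vanishes on $d\big(\chi(u)\zeta_S(v\,du+y\,dx)\big)$. Using (3), we obtain
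$$I_t(\chi')=\lim_{S\to\infty}C_t(\chi\,\zeta_S\,\omega_0)\qquad(\chi\in C_c^\infty(\mathbb R)).\tag{4}$$

## 3. A curve with a curl

Fix smooth functions $\xi$ (odd) and $\eta$ (even) with the following properties.

* $(\xi,\eta)=(s,0)$ for $|s|\ge3$, and $\eta'<0$ on $(0,3)$.
* $\xi'(0)<0$, $\xi(1)=0$, and $\xi'$ has exactly one positive zero, which is simple.
* $\int\eta\,d\xi=0$.

The last integral equals $2\int_0^3\xi|\eta'|\,ds$. Since $\xi$ changes sign, it vanishes for a suitable choice of $\eta'$.

For $a,b>0$ let $\gamma^{a,b}=(a\xi,b\eta)$. Its only double point is at $s=\pm1$. Its loop has area $ab\mathcal A_0$, where $\mathcal A_0=-\int_{-1}^1\eta\,d\xi>0$. Let $T(a,b)$ be its lifetime.

**Lemma 3.** *Let $\gamma_t=(x,y)$ be the flow of $\gamma^{a,b}$, and let $w(t)=-\min_{s\ge0}x$.*

*(a) The curve $\gamma_t$ consists of three $x$-monotone arcs, with turning points at $x=\pm w$. It has exactly one double point, which is transverse. The loop area satisfies $\mathcal A'<-\pi$. In particular $T(a,b)<ab\mathcal A_0/\pi$.*

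*(b) $\int_{\gamma_t}y\,dx=2\pi t$.*

*(c) $w(t)\to0$ as $t\to T(a,b)$.*

*(d) $\liminf_{b\to\infty}T(1/b,b)\ge\mathcal A_0/\pi$.*

*Proof.* (a), (b). The reflection symmetry persists, and $0\le y\le Ce^{t-|x|}$. By interpolation the ends are smoothly asymptotic to the axis.

With $\sigma$ denoting arclength, $x_\sigma$ and $y_\sigma$ solve $f_t=f_{\sigma\sigma}+\kappa^2f$. The strong maximum principle gives $y_\sigma<0$ for $s>0$, $t>0$. We have $x_\sigma=-1$ at $s=0$ and $x_\sigma\to1$ at infinity. By Sturm's theorem [An], $x_\sigma$ keeps exactly one zero on $s>0$, and this zero is simple. This proves the description of the curve.

On $s>0$ the tangent angle $\vartheta$ lies in $(\pi,2\pi)$. It starts at $\pi$, tends to $2\pi$, and exceeds $3\pi/2$ at the double point. Thus
$$\mathcal A'=-\int_{\rm loop}\kappa\,d\sigma<-\pi,\qquad\frac d{dt}\int y\,dx=\int\kappa\,d\sigma=2\pi.$$

(c) Write $T=T(a,b)$. Both $w$ and the height $\bar y(t)=y(0,t)$ are nonincreasing. Suppose $w\to w_*>0$. We use three graphical descriptions:

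* the top arc is $y=f_1(x,t)$ over $(-w,w)$;
* the arc after it is $y=f_2(x,t)$ over $(-w,\infty)$;
* the half-curve $s>0$ is $x=f_3(y,t)$ over $(0,\bar y)$.

These are locally bounded solutions of the graph equation. Hence they are smooth up to time $T$ in the interiors of their limiting domains, and the estimates for $f_2$ are uniform on $x\ge0$. The strong maximum principle gives $f_2(0,T)>0$ and $\partial_xf_1(\cdot,T)>0$ on $(-w_*,0)$.

So for $t$ near $T$, the arc from the point $x=-w_*/2$ of the top arc to the double point has heights in a compact subinterval of $(0,\bar y(T))$. It is therefore controlled by $f_3$. The curvature is then bounded everywhere, a contradiction.

(d) Let $a=1/b$. Constants below are independent of large $b$, and $t<\mathcal A_0/\pi$. Put $y_c=b\eta(1)$.

The initial curve lies in $\{|x|\le C/b\}\cup\{y=0\}$. Compare it with a circle of radius $y_c/2$, centered at height $y_c$, lying just to the right of this strip. By avoidance, the point of the half-curve at height $y_c$ satisfies $x\le C/b$ for as long as it exists. Also $w\le C/b$. By (a), the total variation of $x$ on the part of the half-curve above height $y_c$ is at most $C/b$.

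Let $k(y)$ rise from $0$ to $1$ on $[y_c,y_c+1]$, with $0\le k'\le2$. Set $J=\int_{s\ge0}k(y)\,x\,dy$. Then $J\le\mathcal A/2$ and $J(0)\ge\mathcal A_0/2-C/b$. Moreover
$$J'=-\int_{s\ge0}k\,d\vartheta=-\frac\pi2k(\bar y)+\int_{s\ge0}\Big(\vartheta-\frac{3\pi}2\Big)k'(y)\,y_\sigma\,d\sigma\ge-\frac\pi2-\frac Cb,$$
because $|\vartheta-3\pi/2|\le\frac\pi2|x_\sigma|$. By (c), $\mathcal A\to0$ at the singular time. This proves (d). ∎

By (a) and (d) there is $b_1>1$ with $T(1/b_1,b_1)>T(1,1)$. By lower semicontinuity, $T(1/b,b)$ attains its minimum $T_0$ over $[1,b_1]$ at some $b_0<b_1$. Fix $\lambda\in(0,1)$ and $T_+$ with
$$T_0<T_+<\lambda^2\,T(1/b_1,b_1).$$

**Lemma 4.** *Let $\gamma_t$ be the flow of $\gamma^{1/b_0,b_0}$. Suppose a generalized flow agrees with $\mathbb R\times\{0\}\times\gamma_t$ for $t<T_0$. If $\int\psi=1$, then $I_t(\psi)=2\pi T_0$ for all rational $t\in(T_0,T_+)$.*

*Proof.* The maximum principle gives $v=0$ on $K$.

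Take $t'<T_0$ and put $w=w(t')$. The curve $\gamma_{t'}$ is a graph over $|x|>w$. Enclose it between smooth graphs $0\le f^-\le f^+\le Ce^{-|x|}$ that agree with it for $|x|\ge3w$, with $C$ independent of $t'$. By Lemma 3, $\int f^\pm dx\to2\pi T_0$ as $t'\to T_0$.

Evolve $f^\pm$ from time $t'$ by the graph equation. Their integrals are conserved, and the exponential bound persists uniformly up to time $T_+$.

We claim that $f^-\le y\le f^+$ on $K$ for $t\ge t'$. Let
$$G=f^++e_0\,e^{Bt}\sqrt{1+u^2+x^2},\qquad e_0>0,$$
and suppose $y-G$ has a first zero on $K$. Apply (V) to $y-G+Nv^2$ and let $N\to\infty$. The resulting planes converge to the tangent plane of the graph of $G$ inside $\{v=0\}$. Hence at that point
$$G_t\le\Big(\delta_{ij}-\frac{G_iG_j}{1+|DG|^2}\Big)G_{ij}.$$
The coefficients are bounded Lipschitz functions of $DG$, and $f^+$ is a solution with bounded second derivatives. So this inequality is false when $B$ is large, independently of $e_0$. Letting $e_0\to0$ gives $y\le f^+$. The lower bound is proved in the same way.

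Fix $t>T_0$ and let $t'\to T_0$. By the interior estimates, $f^\pm(\cdot,t)$ subconverge smoothly. The two limits are ordered and both have integral $2\pi T_0$, so they are one function $f$. Thus $y=f(x)$ on $K_t$.

Since $C_t$ has locally finite mass, $I_t(\psi)=C_t(\psi f\,du\wedge dx)$. The form $\psi\zeta_Sf\,du\wedge dx$ is closed, and can be cut off in $v,y$ away from $K$. By (H) its value on $C_t$ equals its value on $C_0$, which is $\int\zeta_Sf\,dx$. Let $S\to\infty$. ∎

## 4. A Lagrangian model with no nonnegative continuation

The function $m(s)=\int_{-\infty}^s\eta\,d\xi$ is supported in $[-3,3]$. For positive functions $a(u),b(u)$, define
$$L[a,b](u,s)=\big(u,\ -a'b\,\xi\eta+(ab)'m,\ a\xi,\ b\eta\big),\tag{5}$$
oriented by $du\wedge ds$. The pullback of $\omega_0$ is $(v_s+x_uy_s-x_sy_u)\,du\wedge ds$, which vanishes. So (5) is a proper Lagrangian immersion.

### 4.1 A surviving curl

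Let $\ell$ be a smooth nonincreasing function with $\ell=1$ on $(-\infty,0]$ and $\ell=\lambda$ on $[1,\infty)$. Let $Y=L[a,b]$, where $(a,b)=\ell(\varepsilon_0u)\,(1/b_1,b_1)$.

**Lemma 5.** *For small $\varepsilon_0$, the flow $Y_t$ exists on $[0,T_+]$ and satisfies $I_t(\psi)=2\pi t$ whenever $\int\psi=1$. There are $u_1$ and $r>0$ such that, for $t$ near $T_0$, the part of $Y_t$ in $\{|u-u_1|\le4r\}$ is embedded, with a tubular neighborhood of uniform width.*

*Proof.* As $\varepsilon_0\to0$, the pointed limits of $Y$ are planes and products of lifetime greater than $T_+$. So Lemma 1 gives existence.

The flow stays Lagrangian, because $\cos\alpha$ solves a linear heat equation with bounded potential. By (4), $I_t(\psi)$ depends only on $\int\psi$. Move the support of $\psi$ to $u=-\infty$. Lemma 1, the bound (3) and Lemma 3(b) then give the value $2\pi t$.

By (3) and the curvature bounds, $Y_t$ is a single graph over the $(u,x)$-plane for large $|x|$, uniformly in $\varepsilon_0$. Elsewhere Lemma 1 shows that it is uniformly close to the product flows. So for small $\varepsilon_0$, each level set of $u$ in $Y_{T_0}$ projects to a curve in the $(x,y)$-plane with exactly one double point, and this point is transverse.

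Let $\mathcal B(u)$ be the area of the loop of this curve, and $\Delta(u)$ the change of $v$ along the loop. Apply Stokes' theorem, with the primitive $-v\,du-y\,dx$ of $\omega_0$, to the Lagrangian strip swept out by the loops. This gives $\mathcal B'=-\Delta$.

If $\mathcal A$ denotes the loop area for $\gamma^{1/b_1,b_1}$, then
$$\mathcal B(+\infty)=\lambda^2\mathcal A(T_0/\lambda^2)<\mathcal A(T_0)=\mathcal B(-\infty).$$
Hence $\Delta(u_1)\ne0$ for some $u_1$, and $Y_{T_0}$ is embedded in a slab around $u=u_1$. The graphical ends give the uniform tubular neighborhood, which persists for nearby times. ∎

Fix this $Y$. Fix also $\psi\ge0$, supported in $|u-u_1|<r$, with $\int\psi=1$.

**Lemma 6.** *If a generalized flow agrees with $Y_t$ for $t<T_0$, then $I_t(\psi)=2\pi t+o(t-T_0)$ as $t\downarrow T_0$ through rational values.*

*Proof.* Fix a rational $t_1>T_0$ close to $T_0$, and put $N=(t_1-T_0)^{-1/2}$. Let $d(\cdot,t)$ be the distance to $Y_t$. By (2), $d=0$ on $K_{T_0}$, and $d\le C/N$ on $K$ for $t\le t_1$. We improve this bound near $u=u_1$.

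Consider a point with $|u-u_1|\le3r$ and $d>0$ small. Let $k_1,k_2$ be the principal curvatures in the direction $Dd$ at the nearest point of $Y_t$. The eigenvalues of $D^2d$ are $-k_i/(1-dk_i)$ for $i=1,2$, together with $1/d$ and $0$. The zero eigenvalue belongs to $Dd$. Also $d_t=-k_1-k_2$. Therefore every 2-plane $\Pi$ satisfies
$$d_t-\operatorname{tr}_\Pi D^2d\le Cd+C|\nabla^\Pi d|^2.\tag{6}$$

Set
$$G=2e^{-3rN}\cosh\big(N(u-u_1)\big)\,e^{3N^2(t-T_0)}.$$
On $K\cap\{T_0\le t\le t_1\}$ we have $d<G$ when $t=T_0$, when $|u-u_1|=3r$, and, by (3), when $|x|$ is large. Suppose $d-G$ has a first zero in the slab. There $G=d\le C/N$, and the plane given by (V) satisfies $|\nabla^\Pi d|=|\nabla^\Pi G|\le NG$. So (V) and (6) give
$$0\le CG+CN^2G^2-3N^2G+N^2G,$$
which is false for large $N$. Hence
$$d\le Ce^{-rN}\quad\text{on }K_{t_1}\cap\{|u-u_1|\le2r\}.$$

Let $\beta=\psi\,\zeta_N\,y\,du\wedge dx$, and let $P$ be the nearest point projection to $Y_{t_1}$. The form $P^*\beta$ is closed in the tubular neighborhood, and can be cut off away from the flow for times near $T_0$. Apply (H), to both $C_t$ and $Y_t$, between $t_1$ and a time just before $T_0$. This gives
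$$C_{t_1}(P^*\beta)=\int_{Y_{t_1}}\beta.$$
The homotopy formula along the segments of $P$, together with the mass bound, gives $|C_{t_1}(\beta-P^*\beta)|\le CNe^{-rN}$. By (3), removing $\zeta_N$ costs $O(e^{-N})$. Both errors are $o(N^{-2})$, so Lemma 5 finishes the proof. ∎

### 4.2 Joining the two curls

Let $L^\varepsilon=L[a,b]$, where:

* $(a,b)=(1/b_0,b_0)$ for $u\le-2/\varepsilon$;
* on $[-2/\varepsilon,-1/\varepsilon]$, we have $a=1/b$, and $b$ increases from $b_0$ to $b_1$ as a fixed smooth function of $\varepsilon u$;
* $(a,b)$ is as in $Y$ for $u\ge-1/\varepsilon$.

Note that $(ab)'\le0$ everywhere.

As $\varepsilon\to0$, the pointed limits of $L^\varepsilon$ are $Y$, planes, and a compact family of products of lifetime at least $T_0$. Let $T_\varepsilon$ be the minimum of $T_0$ and the lifetime of $L^\varepsilon$. By Lemma 1, $T_\varepsilon\to T_0$.

**Proposition 7.** *Given $\Lambda$, for all small $\varepsilon$ there is no nonnegative generalized flow with bound $\Lambda$ that agrees with $L^\varepsilon_t$ for $t<T_\varepsilon$.*

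*Proof.* Suppose such flows exist for $\varepsilon_n\to0$. The function $\psi(\cdot+3/\varepsilon_n)-\psi$ is the derivative of a nonnegative compactly supported function. By (4),
$$I^n_t\big(\psi(\cdot+3/\varepsilon_n)\big)\ge I^n_t(\psi).$$

Take two subsequential limits, one centered at $u=-3/\varepsilon_n$ and one at $u=0$. By Lemma 1, the first satisfies the hypothesis of Lemma 4 and the second that of Lemma 6. The constant in (3) is uniform, so the inequality passes to the limit. It gives
$$2\pi T_0\ge2\pi t+o(t-T_0)\qquad(t\downarrow T_0),$$
a contradiction. ∎

The surfaces $L^\varepsilon$ have a uniform area bound $\Lambda_0$ in unit balls. From now on, fix $\varepsilon$ so that Proposition 7 holds for the constant $\Lambda(\Lambda_0,T_+)$ of Lemma 2.

## 5. Proof of Theorem A, parts (1) and (2)

We approximate $L^\varepsilon$ by embedded symplectic planes. The new parts must stay smooth until nearly time $T_\varepsilon$. Let $P_\delta$ be the symplectic plane $\{v=\delta x,\ y=0\}$.

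**Proposition 8.** *For small $\delta>0$ there are embedded symplectic planes $X_\delta\subset\mathbb R^4$ with the following properties.*

*(a) $X_\delta$ is the image of $P_\delta$ under a compactly supported Hamiltonian isotopy.*

*(b) All $|\nabla^kA|$ are bounded uniformly in $\delta$, and $X_\delta\to L^\varepsilon$ smoothly on compact sets.*

*(c) Every pointed limit as $\delta\to0$ is $L^\varepsilon$, a plane, or a member of a fixed compact family of products of lifetime at least $T_0$.*

*Proof.* **Undoing a curl.** Let $q$ be smooth and odd, with $q'>0$ on $(-4,4)$ and $q'=0$ elsewhere. Consider the following curves in $(v,x,y)$-space:
$$\Gamma_{a,b,c,h}(s)=\big(hq(s),\ a((1-c)\xi(s)+cs),\ b\eta(s)\big).$$
Start from parameters $(a,b,0,0)$ with $T(a,b)>T_0$. Define a *closing path* in five steps.

1. Raise $h$ to a small value $h_0>0$.
2. Multiply $(a,b,h)$ by a factor increasing from $1$ to a large number $Q$.
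3. Decrease $b$ to $0$.
4. Raise $c$ to $1$.
5. Decrease $h$ to $0$.

All these curves are immersed, and the last is a straight line.

All their lifetimes exceed $T_0$ if $h_0$ is small and $Q$ is large. In step 1 this follows from lower semicontinuity, and in step 2 from scaling. The curves of steps 3–5 are the $Q$-fold dilates of a compact family independent of $Q$, so their lifetimes are at least a constant times $Q^2$.

**The surface.** Define smooth functions $(a,b,c,h)(u)$ as follows.

* For $|u|\le1/\delta$, use the parameters of $L^\varepsilon$, with $c=h=0$.
* As $u$ increases from $1/\delta$, follow a closing path.
* As $u$ decreases from $-1/\delta$, first multiply $(a,b)$ by a factor increasing from $1$ to $2$, and then follow a closing path.

On the two outer regions the parameters are fixed functions of $\delta u$. They pause between steps and are eventually constant. By construction,
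$$\text{wherever }(ab)'>0,\text{ we have }h\ge h_0\text{ and }(ab)'=O(\delta).\tag{7}$$

Set
$$X_\delta(u,s)=\big(u,\ v,\ a((1-c)\xi+cs),\ b\eta\big),$$
$$v=\delta as+hq(s)\zeta(\delta^2s)-a'b\,\xi\eta+(ab)'m.$$
This surface agrees with $P_\delta$ outside a compact set. Since $b$ vanishes near the support of $c$, the computation for (5) gives
$$X_\delta^*\omega_0=\big[\delta a+h\,\partial_s\big(q(s)\zeta(\delta^2s)\big)\big]\,du\wedge ds.\tag{8}$$
The bracket is at least $\delta\min a-C\delta^2$, which is positive for small $\delta$. So $X_\delta$ is a symplectic immersion.

To prove injectivity, fix $u$. If $b(u)>0$, only the parameters $s=\pm1$ have the same $(x,y)$. By (7),
$$v(u,1)-v(u,-1)=2\delta a+2hq(1)-(ab)'\mathcal A_0>0.$$
If $b(u)=0$, then $b'(u)=0$, and $v_s>0$ by (8). So $X_\delta$ is embedded.

For $|s|\ge4$ the surface is the graph
$$y=0,\qquad v=\delta x\pm hq(4)\,\zeta(\delta^2x/a),$$
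whose derivatives of positive order are all $O(\delta)$. Outside a fixed $u$-interval, the derivatives of the parameters are also $O(\delta)$. This proves (b) and (c).

**The isotopy.** Replace $b$ by $\theta b$, and let $\theta$ decrease from $1$ to $0$. Formula (8) and the proof of injectivity remain valid. At $\theta=0$ the surface is a graph $\{x=f(u,v),\ y=0\}$, with $f=v/\delta$ outside a compact set. All such graphs are symplectic, so we can interpolate linearly to $P_\delta$.

We now have an isotopy of embedded symplectic planes, fixed outside a compact set. Parametrize it by maps $j_\theta:P_\delta\to\mathbb R^4$ that equal the inclusion near infinity. By Stokes' theorem and Moser's argument, we may take $j_\theta^*\omega_0$ to be independent of $\theta$.

Then $j_\theta^*(\iota_{\partial_\theta j}\omega_0)$ is a closed compactly supported 1-form on a plane. It is therefore the differential of a compactly supported function. Extend this function to $\mathbb R^4$, with compact support, so that its full differential along the surface is $\iota_{\partial_\theta j}\omega_0$. These Hamiltonians generate the isotopy, which proves (a). ∎

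**Transplanting to $M$.** Choose a Darboux chart inside $U$, centered at a point of $\Sigma$, with $g$ Euclidean at the origin. By the relative Darboux theorem, some germ of a symplectomorphism fixing $0$ carries $\Sigma$ to $P_\delta$. Rescaling joins this germ to its linear part, and $Sp(4,\mathbb R)$ is connected. Cutting off the generating Hamiltonians, we obtain a Hamiltonian isotopy in $U$ after which $\Sigma$ equals $P_\delta$ in a ball $B_{4R}$, where $R=R(\delta)$.

Inside this ball, replace $P_\delta$ by $\rho X_\delta$, and call the result $\Sigma_\delta$. For small $\rho$, Proposition 8(a) shows that $\Sigma_\delta$ is obtained from $\Sigma$ by a Hamiltonian isotopy supported in $U$.

Choose $\rho=\rho(\delta)\to0$ so fast that $\rho^2T_+<\tau$, and that the surfaces $\Sigma_\delta\subset(M,\rho^{-2}g)$ still satisfy Proposition 8(b) and (c). This is possible because, for fixed $\delta$, the rest of the surface and the ambient metric become flat as $\rho\to0$. Any smaller $\rho(\delta)$ also works.

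We claim that for some $\delta$, no surface in some neighborhood of $\Sigma_\delta$ has a nonnegative weak continuation on $[0,\rho^2T_+)$.

Suppose not. Take $\delta_n\to0$, and choose surfaces with such continuations so close to $\Sigma_{\delta_n}$ that (b) and (c) still hold after rescaling. By Lemma 1, for each $T'<T_\varepsilon$ their rescaled flows are smooth on $[0,T']$ for large $n$, and converge to $L^\varepsilon_t$. By Lemma 2, the continuations subconverge to a nonnegative generalized flow with bound $\Lambda$. This contradicts Proposition 7.

The claim proves (2). A smooth flow on $[0,\rho^2T_+)$ would stay symplectic, and so would be its own nonnegative continuation. Hence $T<\rho^2T_+<\tau$, which proves (1). ∎

## 6. Proof of Theorem A, part (3)

In the construction above, take $R$ so small that $|X|^2$ is $g$-convex on $B_{4R}$. Take $\rho$ so small that the replacement occurs in $B_{R/2}$, and shrink $\mathcal U$ if necessary. Then the part $D$ of the initial surface lying in $\bar B_{2R}$ is a disc.

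For a short time the flow stays near the initial surface. By pseudolocality, its curvature is bounded outside $B_R$ for $t<\min(t_0,T)$, where the bound and $t_0$ are independent of $\rho$. Choose $\rho$ small enough that $T<t_0$, and that points starting outside $B_{2R}$ move by less than $R/2$. By convexity and the maximum principle, the image of $D$ stays in $B_{3R}$.

Thus near any singular point, the flow consists of points of a disc $D$ that is mapped symplectically into a ball on which $\omega=d\nu$.

Suppose a tangent flow is a union of pairwise transverse planes $P_1,\dots,P_k$ of multiplicity one. By local regularity, the rescaled flows converge smoothly away from the origin, up to time $0$. So for $t\in[-1,0)$ they meet the unit sphere transversally in $k$ circles, one near each $P_i$.

Since $\cos\alpha\ge c>0$, each $P_i$ with its limiting orientation is symplectic. Hence $\oint\nu>0$ on each circle, when it is oriented as the boundary of the part inside the unit ball.

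Each component of that part is a compact subsurface of $D$ with nonempty boundary. Suppose a component has at least two boundary circles. Then one of them bounds a disc $E\subset D$ on the side opposite to the component. This gives
$$0<\int_E\omega=-\oint\nu<0,$$
a contradiction.

So there are exactly $k$ components, each a smooth proper flow in the unit ball. The $i$-th converges to $P_i$ with multiplicity one away from the origin. No mass concentrates at the origin, because none does for their union. Local regularity now applies to each component separately, and bounds the curvature up to time $0$. So the point is not singular. ∎

## 7. Proof of Theorem B

**Reduction to curves.** Give $\mathbb{CP}^2$ holomorphic sectional curvature $4$. Let the circle act by $[e^{i\theta}z_1:e^{-i\theta}z_2:z_3]$. Lift $\mathbb{RP}^2$ to the unit sphere, with coordinates
$$p=(\sin\vartheta\cos\varphi,\ \sin\vartheta\sin\varphi,\ \cos\vartheta),$$
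and put $\mu=p_1^2-p_2^2$. Along $\mathbb{RP}^2$ the action is generated by $\frac12J\nabla\mu$. The length $\ell$ of this field satisfies
$$\ell^2=\sin^2\vartheta\,(1-\sin^2\vartheta\cos^22\varphi).$$

A curve on the sphere, called the *profile*, sweeps out an invariant surface. The Kähler angle of the surface is the angle between the profile and $\nabla\mu$. Since $\mathbb{RP}^2$ is totally geodesic and orthogonal to the orbits, the mean curvature of the surface is
$$\vec\kappa-(\nabla\log\ell)^\perp.\tag{9}$$

**The initial profile.** Fix a small $\delta>0$. Put $k=\tan2\delta$ and $W=\{-\delta\le\varphi\le\pi/2+\delta\}$. Near the north pole, use the coordinate $z=(p_1+ip_2)^2$ on $W$. Then $\operatorname{Re}z=\mu$, and $W$ becomes $\{\operatorname{Im}z\ge-k|\mu|\}$.

Choose a smooth function $f(\mu)\ge-k|\mu|$, with equality for $|\mu|\ge1$, such that $f(0)>0$ and $|f'|\le2k$. For small $\sigma>0$, define the profile near the pole by
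$$\operatorname{Im}z=\sigma f(\mu/\sigma).$$
Continue along the two sides of $W$ until $\vartheta=\pi/8$. On $\pi/8\le\vartheta\le\pi/4$, bend the two arms inside $W$, with slope $O(\delta)$, onto the meridians $\varphi=\pi/2$ and $\varphi=0$. Follow these meridians to the equator.

The profile runs from $(0,1,0)$ to $(1,0,0)$. Its angle with $\nabla\mu$ is $O(\delta)$, uniformly for small $\sigma$. Near its endpoints it sweeps out discs in complex lines. The function $\mu$ increases strictly along it, and its interior points have free orbits.

So the profile sweeps out an embedded symplectic sphere, with $\cos\alpha>1-\varepsilon$ when $\delta$ is small. The symplectic area of this sphere is $\pi\int d\mu=2\pi$, twice that of a line. Hence it has degree two.

**Preserved properties.** The circle symmetry and complex conjugation persist under the flow. So the profile moves by (9), with fixed endpoints. As long as the flow is smooth, the following hold.

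* The interior of the profile avoids the fixed points of the action, because the surface is immersed.
* The function $\mu$ increases strictly along the profile, because the surface is symplectic.
* The profile is transverse to the equator at its endpoints. Indeed, equivariance forces the tangent plane there to be the weight $\pm1$ line, which is the $z_3$-direction.
* The interior stays in the open upper hemisphere, by the strong maximum principle and the fact that the equator is stationary.
* The profile stays in $W$. At a maximum of $\varphi$ in $(\pi/2,3\pi/4)$, the velocity (9) strictly decreases $\varphi$, because $\partial_\varphi\ell^2=2\sin^4\vartheta\sin4\varphi>0$. Minima in $(-\pi/4,0)$ are treated symmetrically.

In particular, the surface stays embedded.

**Area.** Fix a small $\rho>0$ and let $B=\{\vartheta\le\rho\}$. For small $\sigma$, the initial surface near the geodesic sphere $\vartheta=\rho$ does not depend on $\sigma$. So pseudolocality gives a time $t_0>0$, independent of $\sigma$, with the following property. For $t<\min(t_0,T)$ the profile crosses $\partial B$ exactly twice, and the positions and angles of the crossings are as close as we wish to their initial values.

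Let $\Omega_t\subset W\cap B$ be the region cut off from the pole by the profile. It is bounded by an arc $\gamma$ of the profile and an arc of $\partial B$ of angular length $\beta\approx\pi/2+2\delta$. Its two exterior angles $e_1,e_2$ are close to $\pi/2$. With $n$ the outward normal, (9) gives
$$\frac d{dt}|\Omega_t|=-\int_\gamma(\kappa+\partial_n\log\ell).$$

The function $\Delta\log\ell$ is bounded on $B$ minus the pole. So the Gauss–Bonnet and divergence theorems give
$$\int_\gamma\kappa=2\pi-e_1-e_2-\beta+O(\rho^2),\qquad\int_\gamma\partial_n\log\ell=-\beta+O(\rho^2).$$
Choose first $\rho$ and then $t_0$ small in terms of $\delta$. Then
$$\frac d{dt}|\Omega_t|=2\beta+e_1+e_2-2\pi+O(\rho^2)\ge\delta.$$

Since $\Omega_t\subset W\cap B$, it follows that
$$\delta\min(t_0,T)\le|W\cap B|-|\Omega_0|.$$
The right side tends to $0$ as $\sigma\to0$. Therefore $T<\varepsilon$ for small $\sigma$. ∎

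## References

[AG] S. Altschuler, M. Grayson, Shortening space curves and flow through singularities, *J. Differential Geom.* 35 (1992).

[An] S. Angenent, The zero set of a solution of a parabolic equation, *J. Reine Angew. Math.* 390 (1988).

[AS] L. Ambrosio, H. M. Soner, Level set approach to mean curvature flow in arbitrary codimension, *J. Differential Geom.* 43 (1996).

[CL1] J. Chen, J. Li, Mean curvature flow of surface in 4-manifolds, *Adv. Math.* 163 (2001).

[CL2] J. Chen, J. Li, Singularities of codimension two mean curvature flow of symplectic surfaces, arXiv:math/0208227.

[CLT] J. Chen, J. Li, G. Tian, Two-dimensional graphs moving by mean curvature flow, *Acta Math. Sinica* 18 (2002).

[CT] J. Chen, G. Tian, Moving symplectic curves in Kähler–Einstein surfaces, *Acta Math. Sinica* 16 (2000).

[CW] A. Cooper, J. Wolfson, Lagrangian flows, Maslov index zero and special Lagrangians, arXiv:1606.02691.

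[CY] B.-L. Chen, L. Yin, Uniqueness and pseudolocality theorems of the mean curvature flow, *Comm. Anal. Geom.* 15 (2007).

[EH] K. Ecker, G. Huisken, Interior estimates for hypersurfaces moving by mean curvature, *Invent. Math.* 105 (1991).

[ES] L. C. Evans, J. Spruck, Motion of level sets by mean curvature III, *J. Geom. Anal.* 2 (1992).

[HL1] X. Han, J. Li, The mean curvature flow approach to the symplectic isotopy problem, arXiv:math/0411284.

[HL2] X. Han, J. Li, Translating solitons to symplectic and Lagrangian mean curvature flows, arXiv:0711.4435.

[HL3] X. Han, J. Li, Long time existence of the symplectic mean curvature flow, arXiv:1107.0829.

[I] T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, *Mem. Amer. Math. Soc.* 520 (1994).

[LO] J. Lotay, G. Oliveira, Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry, arXiv:2305.05744.

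[N1] A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, *Invent. Math.* 168 (2007).

[N2] A. Neves, Finite time singularities for Lagrangian mean curvature flow, *Ann. of Math.* 177 (2013).

[Sz] G. Székelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

[T] G. Tian, Symplectic isotopy in four dimension, *AMS/IP Stud. Adv. Math.* 20 (2001).

[Wa] M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, *J. Differential Geom.* 57 (2001).

[Wh] B. White, A local regularity theorem for mean curvature flow, *Ann. of Math.* 161 (2005).
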